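\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=2.5cm,top=3cm,bottom=3cm,right=2.5cm]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\CP}{\mathbf{CP}}
\DeclareMathOperator{\Int}{Int}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Pseudoconcave complex structures on 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every compact connected oriented 4-manifold with non-empty boundary has a complex structure with strictly pseudoconcave boundary. The homotopy class of almost complex structures and the contact structure on the boundary can both be prescribed, subject only to their obvious compatibility. Pseudoconvex boundary components are also allowed, as long as one component is pseudoconcave. The proof is based on the gluing by which Di Scala, Kasuya and Zuddas turned $\R^4$ into a non-K\"ahler complex surface.
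\end{abstract}

\maketitle

\section{Introduction}

In 1966, Van de Ven \cite{VdV66} found closed almost complex 4-manifolds that admit no complex structure. On an open 4-manifold, by contrast, every almost complex structure is homotopic to an integrable one \cite{La74,Gr86}. Between these extremes lie the compact surfaces whose boundary has non-degenerate Levi form. If the boundary is strictly pseudoconvex, such a surface is a blowup of a Stein domain up to deformation \cite{BdO97}, and the topology of Stein domains is described by Eliashberg's handle theory \cite{El90}. The problem we solve is the opposite one: \emph{which compact 4-manifolds are complex surfaces with strictly pseudoconcave boundary, and with which contact structures on the boundary?}

Several families of examples are known. Gompf \cite{Go13} obtained pseudoconcave structures on Milnor fibers and corks by removing Stein domains from closed complex surfaces. Di Scala, Kasuya and Zuddas \cite{DKZ17} constructed complex structures on $\R^4$ that contain elliptic curves, and inside them Kasuya and Zuddas \cite{KZ23} found a 4-ball with strictly pseudoconcave boundary. By attaching holomorphic 2-handles, Kasuya and Zuddas \cite{KZ24} then proved that every closed contact 3-manifold is the strictly pseudoconcave boundary of \emph{some} compact complex surface, and that any two such manifolds are complex cobordant. There the 4-manifold is an outcome of the construction and is not given in advance.

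\begin{definition}
Let $W$ be a compact oriented 4-manifold whose boundary components are divided into two sets, $\partial W=\partial_+W\sqcup\partial_-W$. A \emph{concave structure} on $W$ is a complex structure, defined on a slightly larger open manifold, for which $\partial_+W$ is strictly pseudoconvex and $\partial_-W$ is strictly pseudoconcave.
\end{definition}

Everything is of class $C^\infty$, and almost complex structures induce the given orientation. We orient $\partial_+W$ as a boundary and $\partial_-W$ in the opposite way. An almost complex structure $J$ determines the oriented plane field of complex tangencies
$$\xi(J)=T\partial W\cap J(T\partial W).$$
For a concave structure, $\xi(J)$ is a positive contact structure. Our main result says that there is no other restriction.

\begin{theorem}\label{main}
Let $W$ be a compact connected oriented 4-manifold with $\partial_-W\neq\emptyset$, and let $\xi$ be an oriented positive contact structure on $\partial_+W\sqcup\partial_-W$. Let $J_0$ be an almost complex structure on $W$ such that $\xi(J_0)$ is homotopic to $\xi$ as an oriented plane field. Then $J_0$ is homotopic to a complex structure $J$ such that:
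\begin{enumerate}
\item $\partial_+W$ is strictly pseudoconvex and $\partial_-W$ is strictly pseudoconcave;
\item $\xi(J)=\xi$;
\item $J$ induces on $\partial_+W$ any prescribed real analytic CR structure with oriented contact plane field $\xi$;
\item $(W,J)$ contains null-homotopic holomorphic tori, and hence is not K\"ahler;
\item every holomorphic function on $(\Int W,J)$ is constant.
\end{enumerate}
\end{theorem}

The contact structure may be tight or overtwisted. The set $\partial_+W$ may be empty or disconnected, and nothing is assumed about the fundamental group or the handles of $W$. To our knowledge, this is the first existence theorem for pseudoconcave surfaces that applies to an arbitrary 4-manifold.

\begin{remark}
The hypothesis $\partial_-W\neq\emptyset$ cannot be dropped, by the results of \cite{VdV66,BdO97} quoted above. The theorem is also special to complex dimension two. In higher dimensions, Rossi's theorem \cite{Ro65} fills every strictly pseudoconcave boundary by a Stein space, and this restricts its contact structure.
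\end{remark}

\begin{corollary}\label{compact}
\leavevmode
\begin{enumerate}
\item Every compact connected oriented 4-manifold with non-empty boundary has a complex structure with strictly pseudoconcave boundary.
\item Let $M$ be a closed connected oriented 4-manifold. Then $M-\Int B^4$ has a complex structure with strictly pseudoconcave boundary inducing the standard contact structure of $S^3$ if and only if $M$ is almost complex.
\end{enumerate}
\end{corollary}

Thus, although integrability fails for closed 4-manifolds, it is restored by removing one ball with standard concave boundary. For instance, (2) applies to $\CP^2\#\CP^2\#\CP^2$, which is almost complex but neither complex nor symplectic. This example shows that the symplectic analogue of Theorem~\ref{main} is false, because a symplectic cap of the standard sphere can be closed up by a ball. Eliashberg and Murphy \cite{EM23} proved an existence theorem for symplectic cobordisms under overtwistedness assumptions.

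The method also gives the following statement for open manifolds. It strengthens the existence of non-K\"ahler complex structures on open 4-manifolds proved in \cite{DKZ18}, and it applies to every exotic $\R^4$.

\begin{corollary}\label{open}
Every almost complex structure on a connected open 4-manifold is homotopic to a complex structure that is exhausted by compact domains with strictly pseudoconcave boundary.
\end{corollary}

The idea comes from \cite{DKZ17}. There, the product of an annulus and a disk is glued holomorphically to an elliptic fibration, by a map whose winding is dictated by the topology one wants. We show that this product can be glued along any torus in an overtwisted pseudoconcave boundary, with any winding and in any homotopy class. Topologically it is a round handle in the sense of Asimov \cite{As75}, so it contains a 3-handle. This is what allows us to reach all 4-manifolds. The handles that we do not want are removed afterwards by Eliashberg's Stein theory, in the manner of \cite{Go13}. Our gluing lemma is a relative of the holomorphic 2-handle of \cite{KZ24} and of Wendl's symplectic round handles \cite{We13}.

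The article has two more sections. Section 2 recalls the theorems of Eliashberg that we need, and derives from them a way of removing handles from a concave structure. In Section 3 we attach handles, and we prove Theorem~\ref{main} and its corollaries.

\section{Overtwisted boundaries and Weinstein cobordisms}

The complex structures on an oriented 4-dimensional vector space form a space homotopy equivalent to $S^2$. Those for which a given oriented plane is a complex line form a contractible space. In particular, two almost complex structures are homotopic over any 1-complex, relative to a subcomplex on which they agree. Homotopies defined on a subdomain will be extended to the whole manifold without comment.

The letter $Z$ denotes a compact set, disjoint from the boundary components that are being modified, on which everything stays fixed. A contact structure on a disconnected manifold is called overtwisted if it is so on each component.

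\begin{theorem}[Eliashberg \cite{El89}; see also \cite{BEM15}]\label{ot}
Let $N$ be a closed oriented 3-manifold.
\begin{enumerate}
\item Let $A\subset N$ be a compact, possibly empty, submanifold of codimension zero. An oriented plane field that is a positive contact structure near $A$ is homotopic, relative to $A$, to a positive contact structure with an overtwisted disk in each component of $N-A$.
\item A path of oriented plane fields joining two positive overtwisted contact structures is homotopic, with fixed endpoints, to a path of contact structures.
\end{enumerate}
\end{theorem}

Part (2) is usually stated for paths that are constant near an overtwisted disk. The general case reduces to this one. Indeed, after moving one endpoint by an isotopy, the two endpoints agree on a ball containing an overtwisted disk. On that ball the path is then a loop, and the loop is contractible because $\pi_1(S^2)=0$.

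\begin{lemma}\label{flex}
Let $J_0$ and $J_1$ be almost complex structures on a compact 4-manifold $X$, homotopic relative to $Z$. Let $N$ be a union of boundary components on which both $\xi(J_0)$ and $\eta=\xi(J_1)$ are positive overtwisted contact structures. Then there is a diffeomorphism $\Phi$ of $X$, isotopic to the identity by an isotopy supported in a collar of $N$, such that $\Phi_*J_0$ and $J_1$ are homotopic relative to $Z$ through structures whose complex tangencies on $N$ are all equal to $\eta$.
\end{lemma}

\begin{proof}
Let $J_t$ be the given homotopy. By Theorem~\ref{ot}(2) and Gray's theorem, there is an isotopy $\Phi_t$ of $N$ such that the paths $\Phi_{t*}\xi(J_0)$ and $\xi(J_t)$ are homotopic with fixed endpoints. Extend $\Phi_t$ to $X$ with support in a collar, and put $\Phi=\Phi_1$.

Consider the path that goes from $\Phi_*J_0$ back to $J_0$ along $\Phi_{t*}J_0$, and then to $J_1$ along $J_t$. Its complex tangencies on $N$ form a contractible loop based at $\eta$. The map $J\mapsto\xi(J)|_N$ is a Serre fibration on the space of structures that agree with $J_0$ on $Z$. Hence the path can be pushed into the fiber over $\eta$.
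\end{proof}

The second result is the ambient form of Eliashberg's existence theorem for Stein structures.

\begin{theorem}[{\cite{El90}, \cite[Theorem 13.4]{CE12}; see also \cite{Go13}}]\label{stein}
Let $Y$ be a 4-dimensional Weinstein cobordism from $(\partial_-Y,\xi_-)$ to $(\partial_+Y,\xi_+)$. Let $J$ be a complex structure on $Y$ for which $\partial_-Y$ is strictly pseudoconcave, with complex tangencies $\xi_-$. Suppose that $J$ is homotopic to an almost complex structure compatible with the symplectic form, through structures with complex tangencies $\xi_-$ on $\partial_-Y$.

Then there is an isotopy of embeddings $h_t\colon Y\to Y$, starting at the identity and fixed near $\partial_-Y$, such that $\partial_+Y$ is strictly pseudoconvex for $h_1^*J$ and its complex tangencies are isotopic to $\xi_+$.
\end{theorem}

In \cite{CE12} the Weinstein structure is assumed to be induced by $J$ near $\partial_-Y$. Since the contact structures agree, this is arranged by a Weinstein homotopy in a collar.

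We use the theorem as follows. Suppose that $X'=Y\cup X$ has a concave structure, where $\partial_-Y\subset\partial_-X'$ and $Y\cap X=\partial_+Y$. If Theorem~\ref{stein} applies to $Y$, then the closure of $X'-h_1(Y)$ contains $X$, is isotopic to $X$, and has a concave structure. Its new boundary $h_1(\partial_+Y)$ carries the contact structure $\xi_+$, up to isotopy.

\begin{proposition}\label{trim}
Let $X'=Y\cup X$ be as above, with a concave structure $J$, and let $Y\cap Z=\emptyset$. Suppose that $Y$ is connected and is built on $\partial_-Y$ with handles of index $1$ and $2$, and that at least one component of $\partial_-Y$ is overtwisted. Then $J|_X$ is homotopic relative to $Z$ to a concave structure on $X$ for which $\partial_+Y$ is overtwisted. The structure is unchanged near the other boundary components of $X$.
\end{proposition}

\begin{proof}
Let $Y_1$ be the union of a collar of $\partial_-Y$ and the 1-handles, and let $N$ be its upper boundary. It is connected because $Y$ is. On the collar take the Weinstein structure given by a strictly plurisubharmonic defining function. Extend it over the 1-handles, attached away from an overtwisted disk. Then $N$ is overtwisted. Since only 1-handles were added, a compatible almost complex structure $J'$ on $Y_1$ is homotopic to $J$ relative to a collar of $\partial_-Y$.

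The 2-handles are contractible. Hence $J$ is homotopic on $Y$, relative to that collar, to a structure $J_1$ that on each 2-handle is the standard compatible structure of a Weinstein handle. By Theorem~\ref{ot}(1), we may also assume that the complex tangencies of $J_1$ on $N$ form a contact structure $\eta$, with an overtwisted disk outside the attaching regions.

Apply Lemma~\ref{flex} on $Y_1$ to $J'$ and $J_1$, and push the Weinstein structure of $Y_1$ forward by $\Phi$. It now induces $\eta$ on $N$, so the standard Weinstein 2-handles extend it over $Y$. The upper boundary still contains an overtwisted disk. By the conclusion of the lemma, a compatible almost complex structure is homotopic to $J_1$, and hence to $J$, relative to a collar of $\partial_-Y$. So Theorem~\ref{stein} applies. The required structure is the pullback of $J$ by the resulting embedding of $X$ in $X'$.
\end{proof}

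\section{Construction of the complex structures}

We twice use the following standard way of rounding corners. If two strictly pseudoconvex hypersurfaces meet transversally, the intersection of their pseudoconvex sides can be smoothed, near the corner, to a strictly pseudoconvex domain. One takes a regularized maximum of strictly plurisubharmonic defining functions. Passing to complements, a corner of a \emph{union} of two strictly pseudoconcave domains can be rounded so that the boundary stays strictly pseudoconcave.

Our 0-handle is the ball of Kasuya and Zuddas. We include a proof, since it is the model for all the other handles.

\begin{proposition}[\cite{KZ23}]\label{ball}
The ball $B^4$, with $\partial_-B^4=S^3$, has a concave structure with overtwisted boundary that contains holomorphic tori in its interior.
\end{proposition}

\begin{proof}
We recall the surface of \cite{DKZ17}. Fix $0<\rho_0<\rho_1<1$ and $1<\rho_2<\rho_1^{-1}$. Let $\mathcal T$ be the elliptic fibration over $\{|w|<\rho_1\}$ with fiber $\C^*/w^{\Z}$ over $w\neq0$ and a nodal fiber over $0$. The branches of
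$$\varphi(w)=\exp\Big(\frac{(\log w)^2}{4\pi i}-\frac{\log w}{2}\Big)$$
differ by powers of $w$. So we can glue $\{1<|z|<\rho_2\}\times\{|u|<\rho_0^{-1}\}$ to $\mathcal T$, over $\rho_0<|w|<\rho_1$, by sending $(z,u)$ to the point $[z\varphi(w)]$ of the fiber over $w=u^{-1}$. For $1<a<b<\rho_2$ and $\rho_0<r<\rho_1$, it is shown in \cite{DKZ17} that
$$K=\mathcal T|_{\{|w|\leqslant r\}}\ \cup\ \{a\leqslant|z|\leqslant b,\ |u|\leqslant r^{-1}\}$$
is a 4-ball with corners.

The boundary of $K$ has three faces. Two of them lie in $\{|z|=a\}$ and $\{|z|=b\}$. The third consists of the points $[z\varphi(w)]$ with $|w|=r$ and $b\leqslant|z|\leqslant a/r$, and $z$ is a single-valued holomorphic function near it. For small $\varepsilon>0$, replace these faces by the zero sets of
$$\log\frac{|z|}{a}+\varepsilon|u|^2,\qquad \log\frac{b}{|z|}+\varepsilon|u|^2,\qquad \log\frac{r}{|w|}+\varepsilon|z|^2,$$
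respectively. Each function is negative on the outer side of its face. Its Levi form is $\varepsilon|du|^2$ or $\varepsilon|dz|^2$, which is positive on the complex tangencies of the face. Near a corner, the exterior is the set where both of the relevant functions are negative. Rounding the corners gives a concave structure on $B^4$, and it contains the fibers of $\mathcal T$ over $0<|w|<r$.

If the boundary were tight, it would be the standard contact sphere \cite{El92}. The almost complex structure would then extend over $S^4$, which is impossible.
\end{proof}

The next lemma performs the same kind of gluing on an arbitrary pseudoconcave boundary. The function $\varphi$ is replaced by the complexification of a real analytic parametrization of a torus. Near $\partial_-X$ we write $X=\{\rho\geqslant0\}$, with $\rho$ a strictly plurisubharmonic defining function, and we use the contact form $\alpha=-d\rho\circ J$.

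\begin{lemma}\label{glue}
Let $X$ have a concave structure, and let $\Sigma\subset\C$ be a closed round disk or annulus. Let $\tau\colon\partial\Sigma\times S^1\to\partial_-X$ be an embedding such that $\alpha$ is positive on the oriented curves $\tau(\partial\Sigma\times\{w\})$. Let $X'$ be the oriented manifold obtained by attaching $\Sigma\times S^1\times[-1,1]$ to $X$ along a tubular neighborhood of the image $T$ of $\tau$.

Then, after an arbitrarily small perturbation near $T$, the structure of $X$ extends to a concave structure on $X'$ in which the surfaces $\Sigma\times\{w\}\times\{0\}$ are holomorphic curves. Outside an arbitrarily small neighborhood of $T$, the hypersurface $\partial_-X$ remains part of $\partial_-X'$.
\end{lemma}

\begin{proof}
Regard $X$ as a domain in an open complex surface $V$. Approximate $\tau$ by a real analytic embedding in $V$, and move $X$ by a $C^\infty$-small isotopy supported near $T$ so that its boundary contains the new tori. Strict pseudoconcavity and the positivity of $\alpha$ are open conditions. So we may assume that $\tau$ is real analytic.

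The tori are transverse to the contact planes, and therefore totally real. Hence $\tau$ extends to a biholomorphism from a neighborhood of $\partial\Sigma\times S^1$ in $\C\times\C^*$ onto a neighborhood of $T$ in $V$. We identify the two neighborhoods, with coordinates $(z,w)$. If $\nu$ is the outward normal of $\Sigma$, then $i\nu$ is the positive tangent of $\partial\Sigma$, and so
$$d\rho(\nu)=\alpha(i\nu)>0 .$$
Thus, near $T$, the hypersurface $\Sigma\times S^1$ meets $\partial_-X$ transversally and lies on the side $\rho\leqslant0$.

For small $\varepsilon>0$, consider the set
$$\big\{(z,w)\in\C\times\C^*\ :\ \big|\log|w|\big|\leqslant\varepsilon(1+|z|^2)\big\}.$$
Let $H$ be its part over $\Sigma$, where near $\partial\Sigma$ the condition $z\in\Sigma$ is replaced by $\rho\leqslant0$. Then $H$ is diffeomorphic to $\Sigma\times S^1\times[-1,1]$. Attach $H$ to $X$ along their common part in $\{\rho=0\}$. Near that part the union is a subset of our coordinate neighborhood. So $X\cup H$ is a compact domain with corners in a complex surface.

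The two free faces of $H$ are the zero sets of
$$\psi_\pm=\varepsilon(1+|z|^2)\pm\log|w|,$$
and $\psi_\pm<0$ on their outer sides. The Levi form of $\psi_\pm$ is $\varepsilon|dz|^2$. It is positive on the complex tangencies of $\{\psi_\pm=0\}$, because these are transverse to $\partial/\partial w$. So both faces are strictly pseudoconcave. For small $\varepsilon$ they are transverse to $\{\rho=0\}$, since $d\rho(\nu)>0$. Near a corner, the exterior of $X\cup H$ is $\{\rho<0\}\cap\{\psi_\pm<0\}$. Rounding the corners completes the proof.
\end{proof}

By a \emph{round handle} we mean a copy of $D^2\times S^1\times[-1,1]$ attached along $\partial D^2\times S^1\times[-1,1]$. On an overtwisted boundary, Lemma~\ref{glue} realizes every round handle in every homotopy class.

\begin{proposition}\label{round}
Let $X'=X\cup R$, where $R$ is a round handle attached to a component $N$ of $\partial_-X$. Let $J$ be an almost complex structure on $X'$ that restricts to a concave structure on $X$ for which $N$ is overtwisted. Then $J$ is homotopic relative to $Z$ to a concave structure on $X'$ for which the new boundary components are overtwisted. The structure is unchanged near the other boundary components.
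\end{proposition}

\begin{proof}
Identify $R$, preserving the orientation, with
$$\big\{(z,w)\in\C\times\C^*\ :\ |z|^2+(\log|w|)^2\leqslant1,\ \ \big|\log|w|\big|\leqslant\tfrac12\big\},$$
so that the attaching region $A$ is the part where $|z|^2+(\log|w|)^2=1$. The core is the solid torus $C=\{|z|\leqslant1,\ |w|=1\}$, with boundary $T\subset N$. Let $L$ be the oriented plane field along $C$ given by the complex line of $\partial/\partial w$. In the standard complex structure, the complex tangencies of $A$ form a positive contact structure. It equals $L$ along $T$, and it is positively transverse to the circles $\partial D^2\times\{w\}$.

Since $R$ retracts to a circle, $J$ is homotopic relative to $Z$ to a structure $J_1$ that is standard near $R$. By Theorem~\ref{ot}(1), we may assume that the complex tangencies of $J_1$ on $N$ form a contact structure $\eta$ with an overtwisted disk in each component of $N-A$.

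By Lemma~\ref{flex}, $J_1|_X$ is homotopic to the concave structure $\Phi_*(J|_X)$ through structures with complex tangencies $\eta$ on $N$. During this homotopy $L$ remains a complex line along $T$. The complex structures that preserve an oriented plane form a contractible space, so the homotopy extends to $X'$ in such a way that $L$ remains complex along all of $C$. Let $J_2$ be its endpoint.

Now apply Lemma~\ref{glue} to $(X,J_2)$, with $\Sigma=D^2$ and the given parametrization of $T$. The small perturbation in that lemma is absorbed by a small homotopy of $J_2$ and $L$. We obtain a concave structure $J_3$ on $X'$ that agrees with $J_2$ on $X$ and for which the disks $D^2\times\{w\}\subset C$ are holomorphic. Every new boundary component contains one of the overtwisted disks chosen above.

It remains to compare $J_2$ and $J_3$. The complex lines transverse to a given complex line form an affine space. Hence there is a field $L'$ of $J_3$-complex lines along $C$ that is transverse to the disks and equals $L$ along $T$. At a point of $C$, consider the pairs consisting of an oriented plane positively transverse to the disk and a complex structure for which this plane is a complex line. These pairs form a contractible space. Thus $(L,J_2)$ and $(L',J_3)$ are homotopic over $C$ relative to $T$. As $X\cup C$ is a deformation retract of $X'$, the structures $J_2$ and $J_3$ are homotopic relative to $X$.
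\end{proof}

Ordinary handles are obtained by combining these gluings with Proposition~\ref{trim}.

\begin{proposition}\label{handle}
Let $X_1=X\cup h$ be oriented, where $h$ is a handle of index $1$, $2$ or $3$ attached to $\partial_-X$. Let $J$ be an almost complex structure on $X_1$ that restricts to a concave structure on $X$. Suppose that at least one of the components of $\partial_-X$ that meet $h$ is overtwisted. Then $J$ is homotopic relative to $Z$ to a concave structure on $X_1$ for which the new boundary components are overtwisted. The structure is unchanged near the other boundary components.
\end{proposition}

\begin{proof}
\emph{Index $1$.} After an isotopy, the two feet of $h$ lie in disjoint Darboux balls that miss an overtwisted disk. In each ball take a small transverse knot, with a standard neighborhood on which the contact structure is $\ker(d\theta+r^2d\phi)$. A torus $\{r=\mathrm{const}\}$ is foliated by the positively transverse circles $\{\phi=\mathrm{const}\}$. Apply Lemma~\ref{glue} to these two tori, with $\Sigma$ an annulus, and let $X'$ be the result.

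Relative to its boundary, $\Sigma\times S^1\cong[0,1]\times T^2$ has one 1-cell, two 2-cells and one 3-cell. Therefore $X'$ is obtained from $X$ by attaching a 1-handle, two 2-handles and a 3-handle. The 1-handle respects the orientation and joins the same components as $h$, so we may identify it with $h$. Turning the other three handles upside down, we get $X'=Y\cup X_1$, where $Y$ is a connected cobordism built on $\partial_-Y$ with one 1-handle and two 2-handles. The chosen overtwisted disk survives in $\partial_-Y$.

Proposition~\ref{trim} now gives a concave structure on $X_1$ with overtwisted new boundary. On $X$ it is homotopic to $J$ relative to $Z$, and such a homotopy extends over a 1-handle.

\smallskip
\emph{Index $2$.} Write $h=D^2\times D^2$, attached along $\partial D^2\times D^2$. The subset
$$R=D^2\times\{y\in D^2:\tfrac12\leqslant|y|\leqslant1\}$$
is a round handle attached to $X$, and $X'=X\cup R$ is the complement of an open ball in the interior of $X_1$. By Proposition~\ref{round}, $J|_{X'}$ is homotopic to a concave structure whose new boundary components are overtwisted.

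Join the boundary sphere of the missing ball to $\partial_-X_1$ by the radial arc $\{0\}\times[\frac12,1]$. Let $Y\subset X'$ be a regular neighborhood of the union of this arc and the two boundary components that it joins. Then $Y$ is a connected cobordism with a single 1-handle. The closure $X''$ of $X'-Y$ is the image of $X_1$ under an embedding that is isotopic to the identity relative to $Z$. Proposition~\ref{trim} gives a concave structure on $X''$ in the homotopy class of $J|_{X''}$, and we pull it back to $X_1$.

\smallskip
\emph{Index $3$.} Write $h=D^3\times[-1,1]$, attached along $\partial D^3\times[-1,1]$. Let $U\subset D^3$ be a tubular neighborhood of a diameter. Then $U\times[-1,1]$ is a 1-handle attached to $X$. The closure $C$ of $D^3-U$ is a solid torus, and $C\times[-1,1]$ is a round handle attached to $X\cup(U\times[-1,1])$. Together they make up $h$. Apply first the case of index $1$, and then Proposition~\ref{round}.
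\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
After a homotopy we may assume that $\xi(J_0)=\xi$. Etnyre and Honda \cite{EH02} proved that every closed connected contact 3-manifold is the upper boundary of a Weinstein cobordism whose lower boundary is overtwisted. Choose one for each component of $(\partial_-W,\xi)$, and let $Y$ be their disjoint union. Put $\widehat W=Y\cup W$, so that $\partial_+\widehat W=\partial_+W$ and $\partial_-\widehat W=\partial_-Y$. Extend $J_0$ to $\widehat W$ by an almost complex structure compatible with the symplectic form of $Y$.

Next we choose the starting domain. If no CR structure on $\partial_+W$ is prescribed, choose a real analytic one; this is possible by approximation and Gray's theorem. A real analytic CR 3-manifold is a hypersurface in some complex surface \cite{AF79}. A thin collar on its pseudoconvex side has a concave structure, with the given hypersurface as upper boundary. Identify this collar with a collar of $\partial_+W$. Let $X_0\subset W$ be its disjoint union with a ball in $\Int W$ that carries the structure of Proposition~\ref{ball}.

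On the collar this structure is homotopic to $J_0$, because the complex tangencies agree on $\partial_+W$. On the ball it is homotopic to $J_0$ because the ball is contractible. So, after a homotopy supported away from $Y$, we may assume that $J_0$ is this concave structure on $X_0$. Let $Z$ be $X_0$ with a thin collar of $\partial_-X_0$ removed. Then $Z$ contains $\partial_+W$, as well as a strictly pseudoconcave ball $B$ with holomorphic tori in it.

Since $\widehat W$ is connected and $\partial_-\widehat W\neq\emptyset$, it is obtained from $X_0$ by attaching handles of index $1$, $2$ and $3$. Attach first those 1-handles that join the component containing the ball to the other components of $X_0$, one at a time. Each of them has a foot on an overtwisted component, so Proposition~\ref{handle} applies. After these steps the whole concave boundary is overtwisted, and Proposition~\ref{handle} applies to each remaining handle in turn. We obtain a concave structure $J'$ on $\widehat W$, with $\partial_-\widehat W$ overtwisted, that is homotopic to $J_0$ relative to $Z$.

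Both $J'$ and $J_0$ induce overtwisted contact structures on $\partial_-\widehat W$. By Lemma~\ref{flex}, after pushing $J'$ forward by a diffeomorphism isotopic to the identity, we may assume that they induce the same one, and that the homotopy between them preserves it. Restricted to $Y$, this is the hypothesis of Theorem~\ref{stein}. Hence there is an embedding $W\to\widehat W$, isotopic to the inclusion relative to $Z$, such that the pullback $J$ of $J'$ is a concave structure and $\xi(J)$ is isotopic to $\xi$ on $\partial_-W$. A further isotopy in a collar of $\partial_-W$ gives $\xi(J)=\xi$.

The structure $J$ is homotopic to $J_0$ and agrees with the initial one on $Z$. This proves (1), (2) and (3). The tori in $B$ are null-homotopic, whereas a K\"ahler form would have positive integral on them, and (4) follows.

Finally, let $f$ be holomorphic on $\Int W$. Through each point of $\partial B$ passes a holomorphic disk that otherwise lies in $\Int B$. By the maximum principle on such disks, the maximum of $|f|$ on $B$ is attained at an interior point. So $f$ is constant on $B$, and hence on $\Int W$. This proves (5).
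\end{proof}

\begin{proof}[Proof of Corollary~\ref{compact}]
(1) A compact oriented 4-manifold $W$ has a spin$^c$ structure \cite{GS99}. If $W$ is connected and has non-empty boundary, it retracts to a 3-complex. The positive spinor bundle, of real rank $4$, then has a nowhere vanishing section, and this defines an almost complex structure $J_0$. Put $\partial_-W=\partial W$. By Theorem~\ref{ot}(1), $\xi(J_0)$ is homotopic to a positive contact structure, so Theorem~\ref{main} applies.

(2) An almost complex structure on $M$ is homotopic to one that is standard on $B^4$, and Theorem~\ref{main} applies to its restriction to $M-\Int B^4$. Conversely, an almost complex structure on $M-\Int B^4$ whose complex tangencies form the standard contact structure extends over $B^4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{open}]
Exhaust the manifold by compact connected domains $W_1\subset W_2\subset\cdots$, each in the interior of the next, such that $W_1$ is a ball and the complement of $\Int W_k$ has no compact component. Put $\partial_-W_k=\partial W_k$. Each component of $W_{k+1}-\Int W_k$ meets both $\partial W_k$ and $\partial W_{k+1}$. Hence $W_{k+1}$ is obtained from $W_k$ by attaching handles of index $1$, $2$ and $3$.

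Start with the structure of Proposition~\ref{ball} on $W_1$. Suppose that, after a homotopy, the structure is concave on $W_k$ with overtwisted boundary. Remove a thin collar from $W_k$ to get a strictly pseudoconcave domain $Z_k$, which contains $W_{k-1}$ if $k>1$. By Proposition~\ref{handle}, a homotopy relative to $Z_k$ makes the structure concave on $W_{k+1}$, again with overtwisted boundary. On each compact set these homotopies are eventually stationary. Their concatenation therefore ends at a complex structure, which is exhausted by the domains $Z_k$.
\end{proof}

\begin{remark}
If $\xi(J_0)=\xi$ and $\xi$ is overtwisted on $\partial_-W$, Lemma~\ref{flex} shows that the homotopy in Theorem~\ref{main} can be chosen to keep the complex tangencies fixed. We make no such claim when a component of $\partial_-W$ is tight. Moreover, on $\partial_-W$ the construction prescribes the contact structure only, and not the CR structure.
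\end{remark}

\end{document}
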